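\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}
\def\R{\mathbb{R}}
\def\cH{\mathcal{H}}
\def\cU{\mathcal{U}}
\def\cP{\mathcal{P}}
\def\cK{\mathcal{K}}
\def\bn{\mathbf{n}}
\def\eps{\varepsilon}

\begin{document}
\begin{abstract}
We study solutions of $\Delta u=f(u)$ whose level sets are Lipschitz graphs, and prove an estimate for the normal which depends neither on $f$ nor on a lower bound for the gradient. It follows that entire solutions of this kind are one-dimensional, in every dimension, if the gradient grows polynomially, and that critical level sets and free boundaries are $C^1$ if the solution vanishes to finite order. We also show that the directions of a steady planar Euler flow of polynomial growth are dense in the circle or in a half circle, unless the flow is a shear flow.
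\end{abstract}

\title[Lipschitz level sets]{Lipschitz level sets for semilinear elliptic equations with arbitrary nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The level sets of solutions to
\begin{equation}\label{eq}
\Delta u=f(u)
\end{equation}
are more regular than $f$ suggests. Koch and Nadirashvili \cite{KN} proved, for a large class of elliptic equations with measurable dependence on $u$, that a Lipschitz solution which increases at a definite rate in one direction has analytic level sets. Their hypothesis has a geometric part: the level sets are Lipschitz graphs. It also has a quantitative part: $|\nabla u|$ is bounded above and below. The second part breaks down at stagnation points, at free boundaries, in thin transition layers and at infinity. In this paper we ask what follows from the geometric part alone, with no information on $f$.

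We write $x=(x',x_n)\in\R^{n-1}\times\R$, $n\ge2$, and $u_i=\partial_iu$. Balls in $\R^n$ and $\R^{n-1}$ are denoted by $B_r$ and $B_r'$.

\begin{defn}
A function $u\in C^1\cap H^2_{loc}$ is called a solution if the vector field $\Delta u\,\nabla u$ is curl free in the sense of distributions. It satisfies the cone condition with constant $L\ge 1$ if
\begin{equation}\label{cone}
|\nabla'u|\le L\,u_n .
\end{equation}
On the open set $\Omega=\{u_n>0\}$ we define the slope of the level sets, $\sigma=-\nabla'u/u_n\in\R^{n-1}$.
\end{defn}

Every locally bounded weak solution of \eqref{eq} with a locally bounded Borel function $f$ is a solution in this sense, since $\Delta u\,\nabla u=\nabla F(u)$ with $F'=f$. So is the stream function of a steady planar Euler flow of class $C\cap H^1_{loc}$. Condition \eqref{cone} says that $u$ is nondecreasing in a cone of directions. The gradient may vanish, even on open sets.

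The first result states that on small balls the slope is almost constant, apart from a set which carries less than any power of the radius of the energy.

\begin{theorem}\label{thm1}
Let $L,N\ge1$ and $0<\delta<1$. There exists $r_0>0$, depending only on $n,L,N$ and $\delta$, with the following property. If $u$ is a solution in $B_1$ which satisfies \eqref{cone} and $0<r\le r_0$, then there is $\kappa\in\R^{n-1}$, $|\kappa|\le L$, such that
\begin{equation}\label{main}
\int_{B_r\cap\{|\sigma-\kappa|>\delta\}}u_n^2\,dx\le r^N\int_{B_1}u_n^2\,dx .
\end{equation}
\end{theorem}

\begin{rem}\label{remexp}
The exceptional set cannot be avoided. For unit vectors $e\neq\tilde e$ close to $e_n$ the function
\[ u=\exp(\Lambda x\cdot e)+\exp(\Lambda x\cdot\tilde e) \]
solves $\Delta u=\Lambda^2u$ and satisfies \eqref{cone}. Its level set through $0$ develops a corner as $\Lambda\to\infty$.
\end{rem}

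Since $r_0$ does not depend on the equation, Theorem \ref{thm1} can be used at infinity. We say that an entire solution has polynomial growth if
\begin{equation}\label{growth}
\int_{B_{R_j}}|\nabla u|^2dx\le R_j^N\qquad\text{for some $N$ and some sequence }R_j\to\infty .
\end{equation}

\begin{theorem}\label{thm2}
Let $n\ge 2$. A solution in $\R^n$ which satisfies \eqref{cone} and \eqref{growth} is a function of one variable $x\cdot e$.
\end{theorem}

This is De Giorgi's conjecture for Lipschitz level sets, for all nonlinearities and for unbounded solutions. For bounded solutions and double well potentials it is due to Barlow, Bass and Gui \cite{BBG}; see also Caffarelli and C\'ordoba \cite{CC}, Savin \cite{Sa08}, and, for combustion type nonlinearities, Audrito and Serra \cite{AS}. These works use the shape of the potential and of its one-dimensional profile. For general $f$, bounded monotone solutions are one-dimensional if $n\le3$ \cite{BCN,GG,AC,AAC}. In higher dimensions the results on De Giorgi's conjecture \cite{Sa09}, including the recent preprints \cite{LLW,OA}, concern the Allen--Cahn equation or potentials of that type, and the conjecture fails for $n\ge9$ \cite{DKW}. To our knowledge Theorem \ref{thm2} is new for general $f$ and $n\ge 4$ even if $u$ is bounded, and in the plane for polynomially growing gradients.

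If $f$ is sublinear then \eqref{growth} is automatic (Corollary \ref{sublinear}). On the other hand the theorem is false if the cone is replaced by one direction, already for $n=2$, and it is false for growth $\exp(|x|^\eps)$, for every $\eps>0$. See Section \ref{sec:examples}.

The example in Remark \ref{remexp} relies on exponential decay. If such decay is excluded then the exceptional set disappears.

\begin{theorem}\label{thm3}
Let $u$ be a solution in $B_1$ which satisfies \eqref{cone}. Suppose that it vanishes to finite order in the sense that, for some $N\ge 1$,
\begin{equation}\label{order}
\osc_{B_r(x)}u\ge r^N\|\nabla u\|_{L^2(B_1)}\qquad\text{if }x\in B_{3/4},\quad\nabla u(x)\ne0,\quad0<r\le\tfrac14 .
\end{equation}
Then $\sigma$ is uniformly continuous on $\Omega\cap B_{1/2}$, with a modulus depending only on $n,L$ and $N$. For every $t$, critical or not, $\partial\{u>t\}$ and $\partial\{u<t\}$ are $C^1$ hypersurfaces in $B_{1/2}$, and their slopes have the same modulus of continuity.
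\end{theorem}

\begin{rem}
At regular points these hypersurfaces are analytic for solutions of \eqref{eq}, by \cite{KN}. At critical points $C^1$ cannot be improved to $C^{1,\mathrm{Dini}}$, see Section \ref{sec:fb}. Our proof uses compactness and gives no explicit modulus.
\end{rem}

In the plane the method needs no monotonicity.

\begin{theorem}\label{thm4}
Let $v\in C\cap H^1_{loc}(\R^2)$ be a steady solution of the incompressible Euler equations with $|v(x)|\le C(1+|x|)^N$ for some $C$ and $N$. Let $\mathcal G\subset S^1$ be the closure of the set of directions $v/|v|$, taken over the points where $v\ne0$. Then $v$ is a shear flow, or $\mathcal G$ is a half circle, or $\mathcal G=S^1$.
\end{theorem}

The starting point of the proofs is the equation $\Div(u_n^2\nabla\sigma)=0$, which has been used for De Giorgi's conjecture since \cite{BCN,GG}. Under our assumptions the weight $u_n^2$ has no known Harnack, Poincar\'e or Sobolev inequality, and there is no Liouville theorem for general bounded weights if $n\ge3$ \cite{Ba}. We use instead that the weight is almost constant along a level set wherever $\sigma$ is almost constant. High powers of a convex function of $\sigma$ concentrate where the slope is extremal. We show that they produce, in a limit, a hyperplane which is everywhere tangent to level sets. If different powers overlap then their average is almost constant. If they do not then one of them lives on a set of small volume, and its density along the hyperplane has a subharmonic logarithm. Two different extremal slopes would thus give two level sets which cross.

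Section \ref{sec:examples} contains applications and counterexamples. Section \ref{sec:calculus} provides the calculus along level sets, and the hyperplanes are constructed in Section \ref{sec:leaves}. Theorems \ref{thm1}, \ref{thm2} and \ref{thm4} are proven in Section \ref{sec:scale}, and Theorem \ref{thm3} in Section \ref{sec:cont}. The four main theorems carry single numbers; all other statements are numbered by section.

\section{Examples}\label{sec:examples}

\subsection{Steady flows of an ideal fluid}\label{sec:euler}

Let $v=(u_2,-u_1)\in C\cap H^1_{loc}$ solve $v\cdot\nabla v=-\nabla p$. Then
\[ \Delta u\,\nabla u=\nabla\big(p+\tfrac12|v|^2\big), \]
so the stream function $u$ is a solution. Conversely every planar solution defines a steady flow. Theorems \ref{thm1} and \ref{thm3} are therefore statements on streamlines which allow stagnation points.

Hamel and Nadirashvili \cite{HN} proved that a smooth steady flow in $\R^2$ with speed between positive constants is a shear flow. Gui, Xie and Xu \cite{GXX} proved that a flow with $|v|=O(\sqrt{\log|x|})$ is a shear flow if its directions omit an open arc. Theorem \ref{thm4} extends this classification to polynomial growth, where one more case appears.

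This case does occur. The obstacle problem $\Delta u=1_{\{u>0\}}$, $u\ge0$, has entire convex solutions whose zero set is bounded by a parabola, see \cite{Sak,EFW}. The gradient grows linearly. By convexity $u$ is monotone in the direction of the axis, so $\mathcal G$ is a half circle. This also shows that the cone in Theorem \ref{thm2} cannot be replaced by a single direction. A rigid rotation has $\mathcal G=S^1$. Without a growth condition every arc shorter than $\pi$ occurs, by the formula in Remark \ref{remexp}.

\subsection{Sublinear equations}

\begin{cor}\label{sublinear}
Let $f$ be a Borel function with $|f(t)|\le C(1+|t|)^\gamma$, $0\le\gamma<1$. Then every locally bounded entire solution of \eqref{eq} which satisfies \eqref{cone} is one-dimensional.
\end{cor}

\begin{proof}
Let $M(\rho)=1+\sup_{B_\rho}|u|$ and $1\le R\le\rho<\rho'\le2R$. In $B_{\rho'}$ the function $u$ is the sum of a harmonic function $h$ and of a Newtonian potential with gradient bounded by $CRM(\rho')^\gamma$. Since $u_n\ge0$, the Harnack inequality applies to $h_n+CRM(\rho')^\gamma$. Together with \eqref{cone} it gives
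\[ \sup_{B_\rho}|\nabla u|\le C\Big(\frac R{\rho'-\rho}\Big)^{n-1}RM(\rho')^\gamma , \]
with $C$ depending on $u$. For $\rho_i=(2-2^{-i})R$ we obtain $M(\rho_i)\le C2^{in}R^2M(\rho_{i+1})^\gamma$, and by iteration $M(R)\le CR^{2/(1-\gamma)}$. Hence \eqref{growth} holds and Theorem \ref{thm2} applies.
\end{proof}

By Remark \ref{remexp} the corollary fails for $f(t)=t$.

\subsection{Free boundaries}\label{sec:fb}

\begin{cor}\label{fb}
Let $f$ be a locally bounded Borel function with
\[ f(t)\operatorname{sign}t\ge c|t|^\gamma\quad\text{for }t\ne0,\qquad c>0,\quad0\le\gamma<1 . \]
Let $u\in H^1\cap L^\infty(B_1)$ solve \eqref{eq} and satisfy \eqref{cone}. Then $\partial\{u>0\}$ and $\partial\{u<0\}$ are $C^1$ in $B_{1/2}$.
\end{cor}

\begin{proof}
Let $\nabla u(x)\ne0$ and, by symmetry, $u(x)\ge0$. Then $v=u-u(x)$ satisfies $\Delta v\ge cv^\gamma$ in $\{v>0\}$. Choose $\bar x$ close to $x$ with $v(\bar x)>0$. For $\beta=2/(1-\gamma)$ and a suitable $A>0$ the function $V=A|\cdot-\bar x|^\beta$ solves $\Delta V=cV^\gamma$. Thus $v-V$ is subharmonic where it is positive, and it is positive somewhere on $\partial B_r(\bar x)$. Letting $\bar x\to x$ we find $\osc_{B_r(x)}u\ge Ar^\beta$. This implies \eqref{order} for large $N$.
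\end{proof}

For particular equations the passage from Lipschitz to smooth free boundaries is classical \cite{AtC,AP,Ca}. Allen, Kriventsov and Shahgholian \cite{AKS} prove $C^\infty$ regularity at flat points of one-phase problems with slowly oscillating, possibly singular $f$. Where these results apply they give more than $C^1$. Corollary \ref{fb} requires no homogeneity, continuity or monotonicity of $f$, and it includes points where two phases branch.

At such points it is optimal. Shahgholian, Uraltseva and Weiss \cite{SUW} show that solutions of the two-phase membrane problem $\Delta u=\lambda_+1_{\{u>0\}}-\lambda_-1_{\{u<0\}}$ satisfy \eqref{cone} near branch points, and that the free boundaries are $C^1$ but in general not $C^{1,\mathrm{Dini}}$.

\subsection{A counterexample with subexponential growth}

\begin{prop}
For every $\eps>0$ there are a nondecreasing $f\in C^1(\R)$ and a solution of \eqref{eq} in $\R^2$ which satisfies \eqref{cone} and $|\nabla u|\le C\exp(|x|^\eps)$, and which is not one-dimensional.
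\end{prop}

\begin{proof}
Fix $0<\gamma<1$ with $1-\gamma<\eps$, and $s,c>0$ with $s^2+c^2=1$, $s^2>\gamma$. For $\Lambda\ge1$ let
\[ g(v)=\Lambda(1+v^2)^{-\gamma/2},\qquad\Theta(v)=\int_{-\infty}^v\exp\Big(\int_0^tg\Big)dt . \]
Define $f(\Theta(v))=\Theta''(v)$, and $f=0$ on $(-\infty,0]$. Then $f'(\Theta)=g'+g^2$ is positive and bounded, and tends to $0$ as $v\to-\infty$. So $f$ is $C^1$, Lipschitz and nondecreasing. We have
\[ \Delta\Theta(v)-f(\Theta(v))=\Theta'(v)\big(\Delta v-g(v)(1-|\nabla v|^2)\big). \]
Hence $\underline u=\Theta(cx_2+s|x_1|)$ is a maximum of two solutions, and thus a subsolution.

To find a supersolution let $\langle x\rangle=(A^2+|x|^2)^{1/2}$ with $A$ large, and
\[ \ell=\langle x\rangle^\gamma,\qquad t=x_1/\ell,\qquad\Phi(t)=\log(2\cosh t),\qquad\bar v=cx_2+s\ell\Phi(t). \]
Then $\Phi\ge|t|$ and $\Phi''=1-\Phi'^2$, and $E=\Phi-t\Phi'$ satisfies $0\le E\le\min\{1,(2+|t|/2)\Phi''\}$. Moreover $|\nabla\ell|\le A^{\gamma-1}$, $|t||\nabla\ell|\le\gamma$ and $|\Delta\ell|\le C\ell\langle x\rangle^{-2}$. Since $\nabla\bar v=(s\Phi',c)+sE\nabla\ell$, we obtain for large $A$ and some $c_0>0$
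\begin{align*}
1-|\nabla\bar v|^2&\ge s^2\Phi''-(2+A^{\gamma-1})(2A^{\gamma-1}+\gamma/2)\Phi''\ge c_0\Phi'',\\
\Delta\bar v&=s\Phi''|e_1-t\nabla\ell|^2/\ell+sE\Delta\ell\le C\Phi''/\ell .
\end{align*}
Also $|\bar v|\le C\langle x\rangle$, so $g(\bar v)\ge\Lambda/(C\ell)$. For large $\Lambda$ the function $\Theta(\bar v)\ge\underline u$ is therefore a supersolution.

By the comparison principle the solutions in $B_R$ with boundary values $\underline u$ increase, as $R\to\infty$, to the least entire solution $u\ge\underline u$, and $u\le\Theta(\bar v)\le\exp(C\langle x\rangle^{1-\gamma})$. Interior estimates give the bound for $\nabla u$. If $c\tau_2\ge s|\tau_1|$ then $u(\cdot+\tau)\ge\underline u$, hence $u(\cdot+\tau)\ge u$. This is \eqref{cone}. Finally $\underline u$ is unbounded on every line, so $u$ is constant on none.
\end{proof}

\section{Calculus along level sets}\label{sec:calculus}

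Let $u$ be a solution in a ball $B$. We do not assume \eqref{cone} in this section and the next. On $\Omega$ we put
\[ w=u_n^2,\qquad d\mu=w\,dx,\qquad T_i=\partial_i+\sigma_i\partial_n\quad(i<n),\qquad\bn=(-\sigma,1), \]
and $\mu=0$ outside $\Omega$. The fields $T_i$ are tangent to the level sets and $\bn$ is normal. The slope is continuous and in $H^1_{loc}(\Omega)$, with $u_n|\nabla\sigma|\le C(1+|\sigma|)|D^2u|$. Differentiating $T_iu=0$ with respect to $x_n$ gives the basic identity
\begin{equation}\label{weight}
T_iu_n=-u_n\,\partial_n\sigma_i .
\end{equation}

Let $\cH$ be the set of bounded continuous $\varphi\in H^1_{loc}(\Omega)$ with $\int|\nabla\varphi|^2d\mu<\infty$, such that $\{\varphi\ne0\}$ is relatively compact in $B$ and $\sigma$ is bounded on this set. The elements of $\cH$ need not tend to zero at $\partial\Omega$. The set $\cH$ is an algebra, and it is stable under multiplication by $\sigma_i$, by $u_n$ and by Lipschitz functions. Functions on $\Omega$ are extended by zero to $\R^n$.

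\begin{lemma}\label{ident}
Let $\varphi\in\cH$. Then $u_n\varphi\in H^1(\R^n)\cap C(\R^n)$ and
\begin{equation}\label{harm}
\int\nabla\sigma_i\cdot\nabla\varphi\,d\mu=0,
\end{equation}
\begin{equation}\label{tang}
\int T_i\varphi\,d\mu=\int\varphi\,\partial_n\sigma_i\,d\mu .
\end{equation}
\end{lemma}

\begin{proof}
We have $w\nabla\sigma_i=u_i\nabla u_n-u_n\nabla u_i$. The divergence of the right hand side is $\partial_n(u_i\Delta u)-\partial_i(u_n\Delta u)=0$. By \eqref{weight}, $\Div(wT_i)=-w\partial_n\sigma_i$ in $\Omega$. This proves the lemma if $\varphi$ has compact support in $\Omega$. In general we multiply $\varphi$ by $\chi_\eps=\min\{1,(u_n/\eps-1)_+\}$. For compact $\cK\subset B$,
\[ \int_{\cK}|\nabla\chi_\eps|^2d\mu\le4\int_{\cK\cap\{\eps<u_n<2\eps\}}|\nabla u_n|^2dx\to0, \]
and all assertions follow as $\eps\to0$.
\end{proof}

Let $q=u_n\varphi$ with $\varphi\in\cH$, and $Y(x)=\int_{-\infty}^{x_n}q(x',s)\,ds$. By the lemma $q$ and $\sigma_iq$ are in $H^1(\R^n)$. Since $\partial_iq+\partial_n(\sigma_iq)=T_iq+q\partial_n\sigma_i$,
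\begin{equation}\label{vertical}
\partial_iY+\sigma_iq=\int_{-\infty}^{x_n}(T_iq+q\,\partial_n\sigma_i)\,ds .
\end{equation}
For $\varphi\in\cH$ we define $X_i\varphi=T_i\varphi-\frac12\varphi\,\partial_n\sigma_i$ and, for $y\in\R^{n-1}$,
\[ V_\varphi(y)=\int(\varphi^2w)(y,s)\,ds,\qquad I_\varphi(y)=\int(|X\varphi|^2w)(y,s)\,ds . \]
The function $V_\varphi$ is continuous with compact support. From \eqref{vertical} with $q=\varphi^2w$ and from \eqref{weight} we get $\partial_iV_\varphi=2\int\varphi\,X_i\varphi\,w\,ds$. Thus
\begin{equation}\label{marginal}
\big|\nabla\sqrt{V_\varphi}\big|^2\le I_\varphi .
\end{equation}
The next lemma converts integral bounds into long pieces of level sets.

\begin{lemma}\label{curve}
Let $\varphi\in\cH$ and let $\xi\in\R^{n-1}$ be a unit vector. Almost every line $\ell\subset\R^{n-1}$ parallel to $\xi$ has the following property. If $y_0\in\ell$, $s>0$ and
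\[ s\int_\ell I_\varphi<V_\varphi(y_0), \]
then $\{\varphi\ne0\}$ contains a $C^1$ curve $(y_0+\tau\xi,h(\tau))$, $|\tau|\le s$, on which $u$ is constant. In particular $h'=\xi\cdot\sigma$.
\end{lemma}

\begin{proof}
The function $g=\varphi\sqrt{u_n}$ is continuous on $\R^n$, and $T_ig=\sqrt{u_n}\,X_i\varphi$ by \eqref{weight}. For almost every $\ell$ its restriction to $U=(\ell\times\R)\cap\{g\ne0\}$ is in $H^1_{loc}(U)$, with the restricted derivatives.

For $(y_0,p)\in U$ let $(y_0+\tau\xi,h(\tau,p))$ be the maximal level curve of $u$ in $U$ with $h(0,p)=p$. By the implicit function theorem these curves are disjoint, and $(\tau,p)\mapsto(y_0+\tau\xi,h)$ is a $C^1$ diffeomorphism onto an open subset of $U$. Differentiating $u(y_0+\tau\xi,h)=u(y_0,p)$ gives $u_n\,\partial_ph=u_n(y_0,p)$. In these coordinates $\partial_\tau g=\xi\cdot Tg$. The curves have bounded slope, so $g\to0$ at their ends.

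If every curve ends at some $|\tau|\le s$, then $g(y_0,p)^2\le s\int|\partial_\tau g|^2d\tau$ for almost every $p$. We multiply by $u_n(y_0,p)$, integrate in $p$ and change variables. This gives $V_\varphi(y_0)\le s\int_\ell I_\varphi$, contrary to the assumption.
\end{proof}

\begin{defn}
An $L$-cap of $u$ is a function
\[ \phi=(|\sigma-\kappa|^2-d^2)\,1_O , \]
where $|\kappa|\le L$, $d>0$, and $O$ is a union of connected components of $\{x\in\Omega:|\sigma-\kappa|>d\}$ on which $|\sigma|\le L$.
\end{defn}

A cap is continuous on $\Omega$, lies in $H^1_{loc}(\Omega)$ and satisfies $0\le\phi\le4L^2$. Its product with a Lipschitz function of compact support is in $\cH$. Caps remain caps under dilations and under restriction to smaller balls.

\begin{lemma}\label{caplemma}
Let $\phi$ be an $L$-cap, $\lambda\ge4$, $c>0$ and $\eta=c\phi^{\lambda/2}$. There is a function
\begin{equation}\label{Gamma}
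\Gamma\ge4\Big(1-\frac1\lambda\Big)|\nabla\eta|^2+\frac\lambda{2L^2}\,\eta^2|\nabla\sigma|^2
\end{equation}
such that, if $\varphi\in\cH$ or if $\varphi$ is Lipschitz with compact support in $B$,
\begin{equation}\label{sub}
-\int\nabla(\eta^2)\cdot\nabla\varphi\,d\mu=\int\Gamma\varphi\,d\mu .
\end{equation}
For Lipschitz $\chi$ with compact support in $B$,
\begin{equation}\label{cacc}
\int\chi^2\Gamma\,d\mu\le6\int\eta^2|\nabla\chi|^2d\mu .
\end{equation}
\end{lemma}

\begin{proof}
We test \eqref{harm} with $2c^2\lambda\phi^{\lambda-1}(\sigma_i-\kappa_i)\varphi$ and sum over $i$. This gives \eqref{sub} with
\[ \Gamma=c^2\lambda(\lambda-1)\phi^{\lambda-2}|\nabla\phi|^2+2c^2\lambda\phi^{\lambda-1}|\nabla\sigma|^2, \]
and \eqref{Gamma} follows from $\phi\le4L^2$. For \eqref{cacc} take $\varphi=\chi^2$ and use $\Gamma\ge3|\nabla\eta|^2$ and the Cauchy--Schwarz inequality.
\end{proof}

\section{Flat limits of level sets}\label{sec:leaves}

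We fix $L\ge1$ and $R\ge2$ and put $a=L+1$, $K=R+a+aR+2$. A pair $P=(z,k)$ in
\[ \cP=\{(z,k)\in\R\times\R^{n-1}:|z|<a,\ |k|<a\} \]
stands for the hyperplane $x_n=z+k\cdot x'$. Let $\cU=B'_R\times\cP$. We consider a sequence of solutions $u^j$ in $B_K$ and often omit the index $j$ on the objects derived from them. As in the theory of varifolds \cite{Al}, we record each point together with its tangent plane:
\[ \pi(x)=(x',\ x_n-\sigma(x)\cdot x',\ \sigma(x)),\qquad x\in\Omega . \]
The coordinates on $\cU$ are $(y,z,k)$. We have $\pi^{-1}(\cU)\subset B_{K-2}$. If $\psi\in C^1_c(\cU)$ then $\psi\circ\pi\in\cH$ and
\begin{equation}\label{chain}
\nabla(\psi\circ\pi)=(\nabla_y\psi,0)+\psi_z\,\bn+O(|\nabla\sigma|),\qquad T_i(\psi\circ\pi)=\psi_{y_i}+O(|\nabla\sigma|).
\end{equation}

\begin{defn}\label{leaf}
We call $P\in\cP$ a leaf of the sequence $u^j$ if there are $\varphi_j\in\cH$ such that
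\begin{enumerate}
\item[(i)] $|x'|<R$ on $\{\varphi_j\ne0\}$, and $(x_n-\sigma\cdot x',\sigma)\to P$ uniformly on these sets,
\item[(ii)] $\int(V_{\varphi_j}+I_{\varphi_j})\,dy$ is bounded,
\item[(iii)] $V_{\varphi_j}$ converges in the sense of distributions in $B'_{R-1}$ to a function $v$ with $\log v\in W^{1,1}_{loc}(B'_{R-1})$.
\end{enumerate}
\end{defn}

A leaf remains a leaf for every subsequence.

\subsection{Leaves do not cross}

\begin{lemma}\label{cross}
If $(z,k)$ and $(\tilde z,\tilde k)$ are leaves of the same sequence then $|k-\tilde k|\le2a/(R-1)$.
\end{lemma}

\begin{proof}
Otherwise the two hyperplanes intersect above a point of $B'_{R-1}$. Let $\xi=(k-\tilde k)/|k-\tilde k|$. A set of positive measure of lines $\ell$ parallel to $\xi$ contains a point $y_0\in B'_{R-1}$ above which they intersect. (For $n=2$ there is just one line.)

Let $\varphi_j,v$ and $\tilde\varphi_j,\tilde v$ be as in the definition. By \eqref{marginal} the functions $V_{\varphi_j}^{1/2}$ are bounded in $H^1$, so they converge to $v^{1/2}$ in $L^2(B'_{R-1})$. By the theorems of Fubini and Fatou we can choose such a line $\ell$ and a subsequence so that the following holds, together with its analogue for $\tilde\varphi_j$.
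\begin{itemize}
\item Lemma \ref{curve} and \eqref{marginal} apply on $\ell$ for all $j$, and $\int_\ell I_{\varphi_j}$ is bounded.
\item $V_{\varphi_j}^{1/2}\to v^{1/2}$ in $L^2(\ell\cap B'_{R-1})$.
\item On $\ell\cap B'_{R-1}$ the function $\log v$ agrees almost everywhere with a continuous real valued function.
\end{itemize}
The convergence is then locally uniform on $\ell\cap B'_{R-1}$. Hence $V_{\varphi_j}(y_0)$ and $V_{\tilde\varphi_j}(y_0)$ have positive limits.

Lemma \ref{curve} now gives $s>0$, independent of $j$, and curves $(y_0+\tau\xi,h_j(\tau))$ in $\{\varphi_j\ne0\}$ and $(y_0+\tau\xi,\tilde h_j(\tau))$ in $\{\tilde\varphi_j\ne0\}$, $|\tau|\le s$. By (i), $h_j-\tilde h_j\to|k-\tilde k|\tau$ uniformly. So the curves meet for large $j$. At a common point $\sigma$ is close both to $k$ and to $\tilde k$, which is impossible.
\end{proof}

\subsection{Existence of leaves}

\begin{prop}\label{exist}
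Let $\phi_j$ be an $L$-cap of $u^j$. Let $\Lambda_j$ be finite sets of powers of $4$ with $\#\Lambda_j\to\infty$ and $\min\Lambda_j\to\infty$. Suppose that, with $D$ independent of $j$,
\begin{equation}\label{doubling}
0<\int_{B_K}\phi_j^\lambda\,d\mu\le D\int_{B_1}\phi_j^\lambda\,d\mu<\infty\qquad\text{for all }\lambda\in\Lambda_j .
\end{equation}
Then a subsequence has a leaf $(z,k)$, and there are points $x_j$ with $\phi_j(x_j)>0$ and $\sigma(x_j)\to k$.
\end{prop}

\begin{proof}
Constants may depend on $n,L,R,D$ and on fixed test functions, but not on $j$. We pass to subsequences without comment. For $\lambda\in\Lambda_j$ let $\eta_\lambda$ be the positive multiple of $\phi_j^{\lambda/2}$ with $\int_{B_1}\eta_\lambda^2d\mu=1$, and let $\Gamma_\lambda$ be the function of Lemma \ref{caplemma}. By \eqref{doubling}, \eqref{cacc} and \eqref{Gamma},
\begin{equation}\label{bounds}
\int_{B_{K-1}}\big(\eta_\lambda^2+|\nabla\eta_\lambda|^2+\lambda\,\eta_\lambda^2|\nabla\sigma|^2+\Gamma_\lambda\big)\,d\mu\le C .
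\end{equation}

\noindent{\bf Step 1: Limit measures.}
Let $\eta=\eta^j$ be any convex combination of the $\eta_\lambda$, $\lambda\in\Lambda_j$. By convexity
\begin{equation}\label{bounds2}
\int_{B_{K-1}}(\eta^2+|\nabla\eta|^2)\,d\mu\le C,\qquad\int_{B_{K-1}}\eta^2|\nabla\sigma|^2d\mu\to0 .
\end{equation}
The images under $\pi$ of the measures $\eta^2\mu$, $\nabla(\eta^2)\mu$ and $4|\nabla\eta|^2\mu$ converge against $C_c(\cU)$ to finite measures $\nu$, $J$ and $E$. For every $Z\in\R^n$ we have $2Z\cdot\nabla(\eta^2)-|Z|^2\eta^2\le4|\nabla\eta|^2$. The inequality passes to the limit, so
\[ J=b\,\nu\quad\text{with }b\in L^2(\nu;\R^n),\qquad|b|^2\nu\le E . \]
Put $\beta_i=b_i+k_ib_n$ for $i<n$. We insert $\varphi=\eta^2\,\psi\circ\pi$ in \eqref{tang}. By \eqref{chain} and \eqref{bounds2} the limit is
\begin{equation}\label{grad}
\nabla_y\nu=\beta\,\nu\qquad\text{in }\cU .
\end{equation}
Let $G=G(k)$ be the inverse of the matrix $(\delta_{il}+k_ik_l)_{i,l<n}$. In Steps 2 and 3 we choose $\eta^j$ so that $\nu\ne0$ and
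\begin{equation}\label{logsub}
-\int\beta\cdot G\nabla_y\psi\,d\nu\ge\int\psi\,\beta\cdot G\beta\,d\nu\qquad\text{for }0\le\psi\in C^1_c(\cU).
\end{equation}

\noindent{\bf Step 2: A dichotomy.}
The gradients of the $\eta_\lambda$ are almost orthogonal. Indeed, for $\lambda\le\lambda'$,
\[ \nabla\eta_\lambda\cdot\nabla\eta_{\lambda'}=\frac{4\lambda\lambda'}{(\lambda+\lambda')^2}\,\big|\nabla\sqrt{\eta_\lambda\eta_{\lambda'}}\big|^2 . \]
Lemma \ref{caplemma} applies to $\sqrt{\eta_\lambda\eta_{\lambda'}}$ with exponent $(\lambda+\lambda')/2$, and $\int_{B_K}\eta_\lambda\eta_{\lambda'}d\mu\le D$. Hence
\[ \int_{B_{K-1}}\nabla\eta_\lambda\cdot\nabla\eta_{\lambda'}\,d\mu\le C\lambda/\lambda' . \]
Let $M=\#\Lambda_j$ and $\bar\eta=M^{-1}\sum_\lambda\eta_\lambda$. Since the exponents are distinct powers of $4$,
\[ \int_{B_{K-1}}|\nabla\bar\eta|^2d\mu\le C/M\to0 . \]
Apply Step 1 to $\bar\eta$. Then $E=0$ and $b=0$. If the limit $\nu$ is not zero then \eqref{logsub} holds trivially, and we go to Step 4.

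Otherwise, for every compact $\cK\subset\cU$,
\[ \frac1M\sum_\lambda\int_{\pi^{-1}(\cK)}\eta_\lambda u_n\,dx\le|B_K|^{1/2}\Big(\int_{\pi^{-1}(\cK)}\bar\eta^2d\mu\Big)^{1/2}\to0 . \]
We exhaust $\cU$ slowly by compact sets and select $\lambda_j\in\Lambda_j$ so that $\eta=\eta_{\lambda_j}$ satisfies
\begin{equation}\label{thin}
\int_{\pi^{-1}(\cK)}\eta\,u_n\,dx\to0\qquad\text{for every compact }\cK\subset\cU .
\end{equation}
We apply Step 1 to this sequence. Now $\nu\ne0$, because $\int_{B_1}\eta^2d\mu=1$ and $\pi$ maps $B_1\cap\{|\sigma|\le L\}$ into a fixed compact subset of $\cU$.

\medskip
\noindent{\bf Step 3: There is no flux across the planes.}
We claim that \eqref{thin} implies
\begin{equation}\label{noflux}
b\cdot(-k,1)=0\qquad\nu\text{-almost everywhere.}
\end{equation}
Write $\rho=\eta^2$, fix $\psi\in C^1_c(\cU)$ and put $\Psi=\psi\circ\pi$. We have to show that $\int\Psi\,\bn\cdot\nabla\rho\,d\mu\to0$. We construct a small test function whose gradient is close to $\Psi\bn$ on most of the mass.

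Let $\chi\in C^1_c(B_{K-1})$ be nonnegative and equal to $1$ on $B_{K-2}$, and let $\tilde\eta=\chi\eta\in\cH$. Put
\[ q=\tilde\eta^2w,\qquad V=\int q\,dx_n,\qquad W=\int\big(|\nabla\tilde\eta|^2+\tilde\eta^2|\nabla\sigma|^2\big)w\,dx_n . \]
Then $\int(V+W)\,dy\le C$, and $|\nabla V|\le C\sqrt{VW}$ by \eqref{marginal}. For parameters $A,H\ge1$ define
\[ \theta=\frac q{A+q},\qquad Y(x)=\int_{-\infty}^{x_n}\theta(x',s)\,ds,\qquad\zeta=\frac H{H+V}. \]
The function $\theta$ is $u_n$ times an element of $\cH$. By \eqref{weight},
\[ |T_i\theta|+\theta|\partial_n\sigma_i|\le CA^{-1}\big(\tilde\eta|\nabla\tilde\eta|+\tilde\eta^2|\nabla\sigma|\big)w . \]
So \eqref{vertical} and the Cauchy--Schwarz inequality give
\[ 0\le Y\le V/A,\qquad|\nabla Y-\theta\,\bn|\le CA^{-1}\sqrt{VW}\quad\text{in }\Omega . \]
Consequently $\varphi=\Psi\zeta Y$ belongs to $\cH$, satisfies $|\varphi|\le CH/A$, and
\[ \nabla\varphi=\Psi\zeta\theta\,\bn+\mathcal R,\qquad|\mathcal R|\le CA^{-1}\Big(\zeta\sqrt{VW}+H(1+|\nabla\sigma|)\Big)1_{B_{K-2}} . \]
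The integral of $|\nabla\rho|w1_{B_{K-2}}$ over a vertical line is at most $2\sqrt{VW}$, and $\zeta V\le H$. With \eqref{bounds2} this gives $\int|\nabla\rho||\mathcal R|\,d\mu\le CH/A$. By \eqref{sub} and \eqref{bounds} also $|\int\nabla\rho\cdot\nabla\varphi\,d\mu|\le CH/A$. Therefore
\begin{equation}\label{part1}
\Big|\int\Psi\zeta\theta\,\bn\cdot\nabla\rho\,d\mu\Big|\le CH/A .
\end{equation}

It remains to remove the factor $\zeta\theta$. Since $|\nabla\rho|=2\eta|\nabla\eta|$ and $1-\zeta\theta\le(1-\theta)+(1-\zeta)$,
\[ \Big|\int\Psi(1-\zeta\theta)\,\bn\cdot\nabla\rho\,d\mu\Big|^2\le C\int\Psi^2(1-\theta)^2q\,dx+C\int(1-\zeta)V\,dy . \]
We have $(1-\theta)^2q\le\sqrt{Aq}$, and $\sqrt q=\eta u_n$ where $\Psi\ne0$. So the first integral tends to zero by \eqref{thin}. The functions $\sqrt V$ are bounded in $H^1(\R^{n-1})$, hence in $L^{2+2/n}$, and $1-\zeta\le(V/H)^{1/n}$. So the second integral is at most $CH^{-1/n}$. Together with \eqref{part1},
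\[ \limsup_{j\to\infty}\Big|\int\Psi\,\bn\cdot\nabla\rho\,d\mu\Big|\le CH/A+CH^{-1/(2n)} . \]
We let $A\to\infty$ and then $H\to\infty$, and obtain \eqref{noflux}.

Now take $\psi\ge0$ and $\varphi=\psi\circ\pi$ in \eqref{sub}. We pass to the limit using \eqref{chain}, \eqref{bounds2}, \eqref{noflux}, \eqref{Gamma} and $\lambda_j\to\infty$:
\[ -\int b\cdot(\nabla_y\psi,0)\,d\nu\ge\int\psi\,dE\ge\int\psi|b|^2d\nu . \]
By \eqref{noflux}, $b=(b',k\cdot b')$. Hence $b'=G\beta$ and $|b|^2=\beta\cdot G\beta$, and we arrive at \eqref{logsub}.

\medskip
\noindent{\bf Step 4: Positivity along the planes.}
Let $m$ be the projection of $\nu+E$ to $\cP$, and disintegrate $\nu=\int\nu_P\,dm(P)$ into measures $\nu_P$ on $B'_R$. Neither \eqref{grad} nor \eqref{logsub} contains a derivative with respect to $P$. Testing with a countable family of products shows that both hold for $\nu_P$, for $m$-almost every $P$, with $\beta\in L^2(\nu_P)$.

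For such $P$, \eqref{grad} shows that $\nu_P=v\,dy$ with $v\in W^{1,1}_{loc}$ and $\nabla v=\beta v$. Then \eqref{logsub} reads
\[ \Div(G\nabla v)\ge v\,\beta\cdot G\beta , \]
where $G$ is a constant positive definite matrix. Thus $v$ is subharmonic for $\Div G\nabla$, and locally bounded. By the Cauchy--Schwarz inequality its mollifications satisfy
\[ \Div(G\nabla v_\eps)\ge\frac{\nabla v_\eps\cdot G\nabla v_\eps}{v_\eps+\eps}. \]
So the functions $\log(v_\eps+\eps)$ are subharmonic. They are locally uniformly bounded above and converge to $\log v$ almost everywhere. By the compactness theorem for subharmonic functions \cite[Section 3.2]{Ho}, either $v=0$, or $\log v$ is subharmonic and locally integrable. In the second case $\log v\in W^{1,1}_{loc}(B'_R)$. Since $\nu\ne0$, this case occurs for a set of $P$ of positive $m$-measure.

\medskip
\noindent{\bf Step 5: Localization.}
By the Besicovitch differentiation theorem we may choose $P_0$ in this set and in the support of $m$, so that it is a Lebesgue point of $P\mapsto\int\psi\,d\nu_P$ for every $\psi\in C_c(B'_R)$. Let
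\[ \gamma_\eps(P)=c_\eps\big(1-|P-P_0|^2/\eps^2\big)_+^2,\qquad\int\gamma_\eps^2\,dm=1 . \]
Choose $\chi_0\in C^1_c(B'_R)$ equal to $1$ on $B'_{R-1}$, and put $\varphi_{j,\eps}=\eta^j\,(\chi_0\gamma_\eps)\circ\pi$. By \eqref{chain}, the tangential derivatives of $\gamma_\eps\circ\pi$ are bounded by $C(\eps)|\nabla\sigma|$. In view of \eqref{bounds2} they do not contribute in the limit, and
\[ \limsup_{j\to\infty}\int(V_{\varphi_{j,\eps}}+I_{\varphi_{j,\eps}})\,dy\le C\int\gamma_\eps^2\,d(\nu+E)=C \]
with $C$ independent of $\eps$. In $B'_{R-1}$ the measures $V_{\varphi_{j,\eps}}dy$ converge to $\int\gamma_\eps^2\nu_P\,dm(P)$ as $j\to\infty$, and these converge to $\nu_{P_0}$ as $\eps\to0$. If $\eps_j\to0$ slowly enough, then $\varphi_j=\varphi_{j,\eps_j}$ satisfies (i)--(iii) of Definition \ref{leaf}. Thus $P_0$ is a leaf. For $x_j$ we take any point with $\varphi_j(x_j)\ne0$.
\end{proof}

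\section{The choice of the scale}\label{sec:scale}

A polynomial bound provides \eqref{doubling} at some intermediate scale, for many exponents and several caps at once.

\begin{prop}\label{key}
Let $L,N\ge1$, $m\in\mathbb N$ and $0<\delta<1$. There exists $r_0=r_0(n,L,N,m,\delta)>0$ with the following property. Let $u$ be a solution in $B_1$, let $0<r\le r_0$, and let $\phi^1,\dots,\phi^m$ be $L$-caps with
\begin{equation}\label{heavy}
\mu\big(B_r\cap\{\phi^i>\delta^2\}\big)>r^N\mu(B_1)\qquad\text{for }1\le i\le m .
\end{equation}
Then there are points $x^i$ with $\phi^i(x^i)>0$ and $|\sigma(x^i)-\sigma(x^l)|<\delta$ for all $i,l$.
\end{prop}

\begin{proof}
Suppose that there are counterexamples $u^j$ with $r=r_j\to0$. Let $R=1+4a/\delta$, and let $K$ be as in Section \ref{sec:leaves}. Put $S=\log(1/r)$. Choose integers $M=M_j\to\infty$ with $4^{3M}\le S$, and let $\Lambda=\{4^p:M<p\le3M\}$. Define
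\[ Z_{i,\lambda}(s)=\int_{B_s}(\phi^i)^\lambda\,d\mu . \]
By \eqref{heavy}, $Z_{i,\lambda}(r)>\delta^{2\lambda}r^N\mu(B_1)$, while $Z_{i,\lambda}(1)\le(2L)^{2\lambda}\mu(B_1)<\infty$. For $\lambda\in\Lambda$ we have $\lambda\le S$, and so
\[ \log\frac{Z_{i,\lambda}(1)}{Z_{i,\lambda}(r)}\le\big(N+2\log(2L/\delta)\big)S . \]
The functions $Z_{i,\lambda}$ are nondecreasing, and there are $\lfloor S/\log K\rfloor$ radii $K^{-1},K^{-2},\dots$ in $[r,1)$. Hence one of these radii $s$ satisfies
\[ \sum_{i=1}^m\sum_{\lambda\in\Lambda}\log\frac{Z_{i,\lambda}(Ks)}{Z_{i,\lambda}(s)}\le C_0M, \]
with $C_0$ independent of $j$. Since $\#\Lambda=2M$, for each $i$ at least $M$ of the exponents satisfy $Z_{i,\lambda}(Ks)\le e^{C_0}Z_{i,\lambda}(s)$.

We replace $u^j$ by $u^j(s\,\cdot)$ and apply Proposition \ref{exist} to each of the $m$ caps in turn. A subsequence has leaves with slopes $k^1,\dots,k^m$, and there are points $x^i_j$ with $\phi^i(x^i_j)>0$ and $\sigma(x^i_j)\to k^i$. By Lemma \ref{cross}, $|k^i-k^l|\le\delta/2$. For large $j$ these points have the required property, a contradiction.
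\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\delta'=\delta/3$. Choose $\kappa_1,\dots,\kappa_m\in\overline{B'_L}$ so that every point of $\overline{B'_L}$ has distance less than $\delta'$ from one of them. By \eqref{cone} the functions $\phi^i=(|\sigma-\kappa_i|^2-4\delta'^2)_+$ are $L$-caps, and $\phi^i>\delta'^2$ where $|\sigma-\kappa_i|>\delta$. Let $r_0$ be given by Proposition \ref{key} with $\delta'$ in place of $\delta$.

If \eqref{main} fails for every $\kappa_i$, then we obtain points with $|\sigma(x^i)-\kappa_i|>2\delta'$ and $|\sigma(x^i)-\sigma(x^1)|<\delta'$. This is impossible for an index $i$ with $|\sigma(x^1)-\kappa_i|<\delta'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We apply Theorem \ref{thm1} to $u(R_j\,\cdot)$ with $r=R_j^{-1/2}$ and exponent $2N+2$. Given $\delta$, for large $j$ there is $\kappa_j$ with
\[ \mu\big(B_{\sqrt{R_j}}\cap\{|\sigma-\kappa_j|>\delta\}\big)\le R_j^{-N-1}\mu(B_{R_j})\le R_j^{-1}. \]
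If $\kappa$ is a limit point of the $\kappa_j$, then the open set $\{|\sigma-\kappa|>2\delta\}\subset\Omega$ has $\mu$-measure zero, so it is empty. As $\delta$ is arbitrary, $\sigma$ equals a constant $k$ on $\Omega$. Outside $\Omega$ the gradient vanishes by \eqref{cone}. Hence $u$ is a function of $x_n-k\cdot x'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
The stream function $u$ is a solution and satisfies \eqref{growth}. We may work with the closure $\mathcal G$ of the directions of $\nabla u$. Let $e$ and $\tilde e$ be end points of components of $S^1\setminus\mathcal G$. We claim that $\tilde e=\pm e$.

Otherwise we rotate so that both vectors have a positive second component. They correspond to slopes $k\ne\tilde k$ in the closure of $\sigma(\Omega)$. An open interval adjacent to $k$ contains no value of $\sigma$; suppose that it lies to the right of $k$, the other case being symmetric. For $\eps=|k-\tilde k|/4$ the set $O=\{k-\eps<\sigma\le k\}$ is then nonempty and open. It is relatively closed in $\{|\sigma-\kappa|>1\}$, where $\kappa=k-\eps-1$. Thus it defines a nonzero $L$-cap $\phi^1$ for some $L$. In the same way $\tilde k$ gives a cap $\phi^2$, and the slopes on $\{\phi^1>0\}$ and on $\{\phi^2>0\}$ differ by at least $2\eps$.

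Choose $0<\delta<\min\{1,\eps\}$ so that both sets $\{\phi^i>\delta^2\}$ are nonempty. With $N$ as in \eqref{growth} and $j$ large, $u(R_j\,\cdot)$ satisfies \eqref{heavy} with $r=R_j^{-1/2}$ and exponent $2N+2$. This contradicts Proposition \ref{key} and proves the claim.

A closed subset of $S^1$ with this property is the whole circle, a half circle, or contained in $\{e,-e\}$ for some $e$. In the last case $u$ is a function of $x\cdot e$ and $v$ is a shear flow.
\end{proof}

\section{Continuity of the normal}\label{sec:cont}

We remove the exceptional set in Theorem \ref{thm1} by De Giorgi's iteration. Lemma \ref{curve} takes the place of the Sobolev inequality. Throughout this section $u$ satisfies the assumptions of Theorem \ref{thm3} and $\|\nabla u\|_{L^2(B_1)}=1$. We put $\gamma=1/(2N+2n)$, and constants depend only on $n,L$ and $N$.

\begin{lemma}\label{step}
Let $B_r(x_0)\subset B_{3/4}$, $0<2d<r$, $0<\eps\le1$ and $|b|\le L+2$. Let $\xi\in\R^{n-1}$ be a unit vector. Then
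\[ \mu\big(B_{r-2d}(x_0)\cap\{\xi\cdot\sigma>b+2\eps\}\big)\le C(\eps d)^{-3}\,m^{1+\gamma},\qquad m=\mu\big(B_r(x_0)\cap\{\xi\cdot\sigma>b\}\big). \]
\end{lemma}

\begin{proof}
We may assume that $m>0$. We first bound the length of steep level curves. Suppose that $u=t$ on a $C^1$ curve $x(\tau)=(y_0+\tau\xi,h(\tau))$, $|\tau|\le s$, which lies in $B_{r-d}(x_0)\cap\{\xi\cdot\sigma>b+\eps\}$. We claim that
\begin{equation}\label{short}
s\le C(\eps d)^{-1}m^\gamma .
\end{equation}
Since $s\le1$, it suffices to prove $s\le Cm^\gamma/\eps$ for curves with $s\le cd$. Here $c$ is so small that all balls used below lie in $B_r(x_0)$.

Let $a=L+1$, $\varrho=\eps s/(3a)$ and $e=(\xi,b)\in\R^n$. By \eqref{cone}, $u(\tilde p)\ge u(p)$ whenever $\tilde p_n-p_n\ge L|\tilde p'-p'|$. In particular $u\ge t$ on the ball $B^-=B_\varrho(x(-s)+a\varrho e_n)$. We have $\partial_eu=u_n(b-\xi\cdot\sigma)$ on $\Omega$, so the negative part of $\partial_eu$ has integral at most $Cm^{1/2}$ over $B_r(x_0)$. Hence the mean of $u$ over $B^-+se$ is at least $t-C\varrho^{-n}m^{1/2}$.

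Since $h'>b+\eps$, the center of $B^-+se$ lies vertically below $x(0)$, at distance at least $\eps s-a\varrho=2a\varrho$. By monotonicity
\[ u\ge t-C\varrho^{-n}m^{1/2}\qquad\text{on }B_\varrho(x(0)). \]
The symmetric argument, starting from $x(s)$, gives $u\le t+C\varrho^{-n}m^{1/2}$ on the same ball. Now \eqref{order} yields $\varrho^{N+n}\le Cm^{1/2}$, which proves \eqref{short}.

Let $\chi$ be a cutoff function supported in $B_{r-d}(x_0)$, equal to $1$ on $B_{r-2d}(x_0)$, with $|\nabla\chi|\le2/d$. Put $\varphi=\chi\,(\xi\cdot\sigma-b-\eps)_+\in\cH$. Testing \eqref{harm} with $\xi_i\chi\varphi$ and with $\sigma_i\varphi^2$, and summing over $i$, gives
\[ \int|\nabla\varphi|^2d\mu\le Cd^{-2}m,\qquad\int\varphi^2|\nabla\sigma|^2d\mu\le4L^2\int|\nabla\varphi|^2d\mu . \]
So $\int I_\varphi\,dy\le Cd^{-2}m$. By \eqref{short} and Lemma \ref{curve}, on almost every line $\ell$ parallel to $\xi$,
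\[ \sup_\ell V_\varphi\le C(\eps d)^{-1}m^\gamma\int_\ell I_\varphi . \]
Integration gives $\int\varphi^2d\mu\le C\eps^{-1}d^{-3}m^{1+\gamma}$. On the set to be estimated we have $\varphi>\eps$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $x_0\in B_{1/2}$ and $0<\delta<1$. We apply Theorem \ref{thm1} in $B_{1/2}(x_0)$ with exponent $3/\gamma+1$. For all sufficiently small $r$, depending only on $n,L,N,\delta$, there is $\kappa$ with
\[ \mu\big(B_r(x_0)\cap\{|\sigma-\kappa|>\delta\}\big)\le(2r)^{3/\gamma+1}. \]
Fix a unit vector $\xi$ and put
\[ r_i=\tfrac r2(1+2^{-i}),\qquad b_i=\xi\cdot\kappa+(2-2^{-i})\delta,\qquad m_i=\mu\big(B_{r_i}(x_0)\cap\{\xi\cdot\sigma>b_i\}\big). \]
Lemma \ref{step} gives $m_{i+1}\le C2^{6i}(\delta r)^{-3}m_i^{1+\gamma}$. Hence $m_i\to0$ provided $m_0\le c(\delta r)^{3/\gamma}$. This holds if $r$ is small in terms of $n,L,N,\delta$. Since $\xi$ is arbitrary and $\sigma$ is continuous on $\Omega$,
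\[ |\sigma-\kappa|\le2\delta\qquad\text{on }\Omega\cap B_{r/2}(x_0). \]
This is the asserted uniform continuity. In particular $\sigma$ extends continuously to $\overline\Omega\cap B_{1/2}$.

By \eqref{cone} the set $\partial\{u>t\}$ is locally a Lipschitz graph, and it is contained in $\overline\Omega$. Let $\bar x\in B_{1/2}$ be one of its points, $k=\sigma(\bar x)$ and $\eps>0$. In a neighborhood of $\bar x$ we have $|\nabla'u+ku_n|\le\eps u_n$, also where $\nabla u=0$. So $u$ is nondecreasing there in all directions $(\xi,k\cdot\xi+\tau)$ with $\tau\ge\eps|\xi|$. Near $\bar x$ the graph is therefore contained in
\[ \big\{x:\ |x_n-\bar x_n-k\cdot(x'-\bar x')|\le\eps|x'-\bar x'|\big\}. \]
Thus it is differentiable at every point, with slope $\sigma$. The same argument applies to $\partial\{u<t\}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAC} G. Alberti, L. Ambrosio and X. Cabr\'e, On a long-standing conjecture of E. De Giorgi: symmetry in 3D for general nonlinearities and a local minimality property, Acta Appl. Math. 65 (2001).

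\bibitem{Al} W. K. Allard, On the first variation of a varifold, Ann. of Math. 95 (1972).

\bibitem{AKS} M. Allen, D. Kriventsov and H. Shahgholian, The free boundary for semilinear problems with highly oscillating singular terms, arXiv:2405.10418.

\bibitem{AP} H. W. Alt and D. Phillips, A free boundary problem for semilinear elliptic equations, J. Reine Angew. Math. 368 (1986).

\bibitem{AC} L. Ambrosio and X. Cabr\'e, Entire solutions of semilinear elliptic equations in $\R^3$ and a conjecture of De Giorgi, J. Amer. Math. Soc. 13 (2000).

\bibitem{AtC} I. Athanasopoulos and L. Caffarelli, A theorem of real analysis and its application to free boundary problems, Comm. Pure Appl. Math. 38 (1985).

\bibitem{AS} A. Audrito and J. Serra, Interface regularity for semilinear one-phase problems, Adv. Math. 403 (2022).

\bibitem{Ba} M. T. Barlow, On the Liouville property for divergence form operators, Canad. J. Math. 50 (1998).

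\bibitem{BBG} M. T. Barlow, R. F. Bass and C. Gui, The Liouville property and a conjecture of De Giorgi, Comm. Pure Appl. Math. 53 (2000).

\bibitem{BCN} H. Berestycki, L. Caffarelli and L. Nirenberg, Further qualitative properties for elliptic equations in unbounded domains, Ann. Scuola Norm. Sup. Pisa 25 (1997).

\bibitem{Ca} L. Caffarelli, A Harnack inequality approach to the regularity of free boundaries. I. Lipschitz free boundaries are $C^{1,\alpha}$, Rev. Mat. Iberoamericana 3 (1987).

\bibitem{CC} L. Caffarelli and A. C\'ordoba, Phase transitions: uniform regularity of the intermediate layers, J. Reine Angew. Math. 593 (2006).

\bibitem{DKW} M. del Pino, M. Kowalczyk and J. Wei, On De Giorgi's conjecture in dimension $N\ge9$, Ann. of Math. 174 (2011).

\bibitem{EFW} S. Eberle, A. Figalli and G. S. Weiss, Complete classification of global solutions to the obstacle problem, arXiv:2208.03108.

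\bibitem{GG} N. Ghoussoub and C. Gui, On a conjecture of De Giorgi and some related problems, Math. Ann. 311 (1998).

\bibitem{GXX} C. Gui, C. Xie and H. Xu, On a classification of steady solutions to two-dimensional Euler equations, arXiv:2405.15327.

\bibitem{HN} F. Hamel and N. Nadirashvili, A Liouville theorem for the Euler equations in the plane, Arch. Ration. Mech. Anal. 233 (2019).

\bibitem{Ho} L. H\"ormander, Notions of Convexity, Birkh\"auser, 1994.

\bibitem{KN} H. Koch and N. Nadirashvili, Partial analyticity and nodal sets for nonlinear elliptic systems, arXiv preprint, 2015.

\bibitem{LLW} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei and K. Wu, Stable De Giorgi conjecture of the Allen--Cahn equation in $\R^3$, arXiv:2609.21680.

\bibitem{OA} OpenAI, A positive resolution of De Giorgi's conjecture in dimension eight, preprint, github.com/openai/math, 2026.

\bibitem{Sak} M. Sakai, Null quadrature domains, J. Analyse Math. 40 (1981).

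\bibitem{Sa08} O. Savin, Entire solutions to a class of fully nonlinear elliptic equations, Ann. Sc. Norm. Super. Pisa (5) 7 (2008).

\bibitem{Sa09} O. Savin, Regularity of flat level sets in phase transitions, Ann. of Math. 169 (2009).

\bibitem{SUW} H. Shahgholian, N. Uraltseva and G. S. Weiss, The two-phase membrane problem---regularity of the free boundaries in higher dimensions, Int. Math. Res. Not. (2007).

\end{thebibliography}
\end{document}
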